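\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,titlesec,hyperref}
\titleformat{\section}[block]{\scshape\filcenter\Large}{\thesection.\ }{0pt}{}
\renewcommand{\thesubsection}{(\thesection\alph{subsection})}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\indent\thesubsection\ }{0pt}{}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
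\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Perf}{Perf}

\title{Fukaya Categories of Degenerating Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_t$ be a one-parameter degeneration of smooth complex affine varieties. Each Weierstrass domain in the associated non-Archimedean variety determines a Stein subdomain of $X_t$, whose wrapped Fukaya category is a localization of $\cW(X_t)$. We prove that these categories satisfy descent for every finite cover, a symplectic analogue of Tate's acyclicity theorem. It follows that the wrapped Fukaya category of any smooth very affine variety is the category of global sections of a constructible sheaf on its tropicalization. In the sch\"on case, the stalks are the wrapped Fukaya categories of the initial degenerations. This establishes Seidel's local-to-global principle for very affine varieties of every dimension and codimension, extending results for curves and for generic complete intersections. In particular, the Fukaya category of a tropically smooth variety is glued from Fukaya categories of hyperplane arrangements.
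\end{abstract}

\section{Introduction}

\subsection{Main Results.}
Near a tropical limit, a very affine variety breaks into simpler pieces, the most basic of which are complements of hyperplane arrangements. The Fukaya categories of many such complements have been computed \cite{AAEKO,LLLM,LP,Nadler}. Seidel \cite{Seidel} proposed that the Fukaya category of the whole variety should be glued from those of its pieces along restriction functors, in the way that coherent sheaves are glued from affine charts. This is known for curves \cite{Lee,PS} and for generic complete intersections in tori \cite{MSZ}. We prove a gluing theorem for arbitrary degenerations of smooth affine varieties, and deduce Seidel's principle for all smooth very affine varieties.

Let $C$ be a smooth complex affine curve, and let $t$ be a regular function on $C$ whose divisor is a single point $0$. Let $X$ be an affine variety which is smooth over $C\setminus\{0\}$. We use $t$ as a coordinate near $0$ and write $X_t$ for the fibre over a small real number $t>0$. Nothing is assumed about the way in which $X_t$ degenerates.

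Let $\KK$ be the field of Puiseux series in $t$, and let $X(\KK)$ be the set of $\KK$-points of $X$ over $C$. A \textbf{generating set} is a finite set $F$ which generates $\mathcal{O}(X)$ as an algebra over $\mathcal{O}(C\setminus\{0\})$. It defines a \textbf{Weierstrass domain} $U=U(F)$ and a Stein domain $U_t$:
\[
U=\{x\in X(\KK)\mid \val f(x)\geq0\text{ for all }f\in F\},\qquad
U_t=\Big\{x\in X_t\ \Big|\ \sum_{f\in F}|f(x)|^2\leq R\Big\}.
\]
Here one first takes $R$ large and then $t$ small, as in the definition of a Milnor fibre. Finite intersections of Weierstrass domains are Weierstrass domains.

\paragraph{Conventions.}
For a Liouville domain or a smooth affine variety $W$, we write $\cW(W)$ for the category of perfect modules over its wrapped Fukaya category \cite{GPS1,GPS2}, with coefficients in $\Z$. Categories are $\Z/2$-graded, or $\Z$-graded if a trivialization of the relative canonical bundle of $X$ is given. A \textbf{localization} is a quotient by a thick subcategory, followed by idempotent completion. All quotients of categories are taken in this sense.

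\begin{theorem}[Descent, Section \ref{ss:proof}]\label{thm:main}
Every Weierstrass domain $U$ determines a localization $\cW(X_t)\to\cW(U)$, with $\cW(U)\simeq\cW(U_t)$. It depends only on the set $U$, it factors through $\cW(U')$ whenever $U\subset U'$, and it is an equivalence when $U$ is sufficiently large. For every cover $U=U_1\cup\dots\cup U_k$ by Weierstrass domains, the natural functor
\[
\cW(U)\longrightarrow\holim_{\emptyset\neq J\subset\{1,\dots,k\}}\cW\Big(\bigcap_{j\in J}U_j\Big)
\]
is an equivalence. The same formula holds after applying any localizing invariant, such as Hochschild homology or nonconnective $K$-theory, to each category.
\end{theorem}

Now suppose that $X$ is a closed subvariety of $(C\setminus\{0\})\times(\C^*)^n$. Its tropicalization $\Trop(X)\subset\R^n$ is the closure of the image of the coordinatewise valuation on $X(\KK)$. For $w\in\mathbb{Q}^n$, the fibre $U_w=\val^{-1}(w)$ is a Weierstrass domain, and the initial degeneration $\ini_wX\subset(\C^*)^n$ is the flat limit of $t^{-w}X_t$.

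\begin{theorem}[Tropical gluing, Section \ref{ss:trop}]\label{thm:trop}
Let $\Sigma$ be a sufficiently fine finite rational polyhedral decomposition of $\Trop(X)$. For rational $w$ in the relative interior of a cell $\sigma$, the localization $\cW_\sigma:=\cW(U_w)$ depends only on $\sigma$. If $\sigma$ is a face of $\sigma'$, there is a localization $\cW_\sigma\to\cW_{\sigma'}$, and
\[
\cW(X_t)\simeq\holim_{\sigma\in\Sigma}\cW_\sigma.
\]
Whenever $\ini_wX$ is smooth, $\cW_\sigma\simeq\cW(\ini_wX)$. If $X$ is sch\"on, one may take for $\Sigma$ any decomposition which defines a tropical compactification.
\end{theorem}

The meaning of sch\"on is recalled in Section \ref{ss:trop}. If $\Trop(X)$ is smooth, that is, locally a Bergman fan with multiplicity one, then all the initial degenerations are complements of hyperplane arrangements \cite{KP}. For a simple real polarized arrangement $\mathbb{V}$, Lee, Li, Liu and Mak \cite{LLLM} identified the partially wrapped Fukaya category of the complement with the perfect modules over the hypertoric convolution algebra $\widetilde{B}(\mathbb{V})$. Together with their theorem, we obtain the following, with $\Z/2$-gradings.

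\begin{corollary}[Section \ref{sec:arr}]\label{cor:arr}
If every initial degeneration of $X$ is the complement of a complex hyperplane arrangement, then $\cW(X_t)$ is a finite homotopy limit of wrapped Fukaya categories of arrangement complements. Each of these is a localization of $\Perf\widetilde{B}(\mathbb{V})$ for a generic real polarized arrangement $\mathbb{V}$.
\end{corollary}

Theorem \ref{thm:main} also applies when there is no ambient torus. Let $Y$ be a smooth affine variety over $C$ with $X=Y\setminus Y_0$, and suppose that $Y_0=\sum_{i=1}^nm_iE_i$ is a divisor with simple normal crossing support. Let $U$ be the Weierstrass domain given by a set of generators of $\mathcal{O}(Y)$, so that $U_t$ is the intersection of the nearby fibre with a large ball. Put $E_I=\bigcap_{i\in I}E_i$. Over $E_I\setminus\bigcup_{j\notin I}E_j$, the leading term of $t$ is a function on the product of the punctured normal bundles of the $E_i$, $i\in I$. Let $\widetilde{E}_I$ be the smooth affine variety on which this function equals $1$.

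\begin{theorem}[Normal crossings, Section \ref{ss:snc}]\label{thm:snc}
There is an equivalence
\[
\cW(U_t)\simeq\holim_{I\neq\emptyset,\ E_I\neq\emptyset}\cW(\widetilde{E}_I),
\]
where the functors $\cW(\widetilde{E}_I)\to\cW(\widetilde{E}_{I'})$ for $I\subset I'$ are localizations.
\end{theorem}

These results express a Fukaya category through its local pieces and the restriction functors between them. We do not identify the restriction functors with functors on a mirror.

\begin{remark}
Both the non-Archimedean setting and the Weierstrass condition matter. A complex annulus is covered by two holomorphically convex discs, whose Fukaya categories vanish, so there is no such theorem for arbitrary holomorphically convex covers of a fixed Stein manifold. On the other hand, $\{\val z=0\}$ is an affinoid subdomain of the affine line which is not a Weierstrass domain, and $\cW(\C^*)$ is not a localization of $\cW(\C)=0$.
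\end{remark}

\subsection{Motivations.}
One reason to compute Fukaya categories of hyperplane arrangements, as in \cite{LLLM}, is to use them as local models. This requires a gluing theorem. The sectorial descent of Ganatra, Pardon and Shende \cite{GPS2} writes a Fukaya category as a colimit of partially wrapped categories. Seidel's proposal, which is based on Mikhalkin's pair-of-pants decompositions \cite{Mikhalkin}, asks instead for a limit of fully wrapped categories along Viterbo restriction functors.

For punctured surfaces this was achieved by Lee \cite{Lee} and by Pascaleff and Sibilla \cite{PS}. Gammage and Shende \cite{GS1,GS2} computed skeleta of very affine hypersurfaces and matched Viterbo restriction with restriction to open subsets of the mirror. The closest result to ours is due to Morimura, Sibilla and Zhou \cite{MSZ}. They prove the local-to-global principle for complete intersections of hypersurfaces whose tropicalizations meet transversely, where the pieces are finite covers of products of pairs of pants, and they deduce homological mirror symmetry in that case. Viterbo restriction has recently been used in a similar spirit for log Calabi--Yau surfaces by Pascaleff \cite{Pascaleff} and for cluster varieties by Hu and Shende \cite{HS1,HS2}. Theorem \ref{thm:main} requires no description of the pieces, of their Lagrangian skeleta, or of a mirror. Its form is modelled on Tate's theorem for the structure sheaf of an affinoid \cite{Tate}.

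Varolgunes \cite{Varolgunes} discovered that Poisson commutativity implies a Mayer--Vietoris property in Floer theory. Abouzaid, Groman and Varolgunes \cite{AGV} prove descent for Poisson commuting covers in their Fukaya category with supports. Poisson commutativity is the mechanism in our proof as well, but here it has to be produced from the algebraic geometry. A second difficulty is that the members of a cover are usually not Liouville subdomains for any one Liouville form. For example, two pairs of pants joined by a neck cannot both be Liouville subdomains, since the neck would then have negative area.

Several other ideas are borrowed. Changing the Liouville form at each gluing step is the strategy of \cite{PS,MSZ}. The deformation in Proposition \ref{prop:commute} is a version of the tailoring of Mikhalkin and Abouzaid \cite{Mikhalkin,Abouzaid}, and it plays the role of the normal forms in \cite{McLean,FP}. Lemma \ref{lem:vanish} is an action argument of the kind used in \cite{Viterbo,BPS}. The final induction is Grauert's bump method \cite{Grauert}.

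\subsection{Idea of the Proof.}
Consider first $X_t=\C\setminus\{0,t,1\}$, cut along $\val z=\frac12$. The pieces are two pairs of pants, and their overlap is an annulus. Restriction to the outer pair of pants kills the arc $(0,t)$, restriction to the inner one kills the arc $(1,\infty)$, and restriction to the annulus kills both. The two arcs end at different punctures, so there are no morphisms between them. For formal reasons, this makes the square of restriction functors Cartesian.

In higher dimensions the contact boundary is connected, and one must prevent Reeb chords from crossing between the two sides. We use a normal crossings model to define a logarithm map $\Lambda_t:X_t\to\R^q$, whose image approaches a polyhedral complex $\Gamma$. Convex functions on $\R^q$ pull back to K\"ahler potentials. For each such potential and all small $t$, we show that $\Lambda_t$ is uniformly close to a map whose components Poisson commute. An action argument then shows that the cocores on the two sides of a cover by two sets are orthogonal.

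A general cover cannot be handled by adding its members one at a time, because a union of convex subsets of $\Gamma$ need not be convex. Instead, we grow the domain from the empty set by small convex bumps, each contained in one member of the cover. Every step is a cover by two sets, with its own K\"ahler potential. All the categories which occur are quotients of the single category $\cW(X_t)$, so no coherence problem arises from changing the potential.

\subsection{Outline.}
Section \ref{sec:viterbo} collects the facts about Viterbo restriction that we need, together with a vanishing criterion. Section \ref{sec:geometry} studies K\"ahler potentials on a degeneration and constructs the commuting functions. Theorem \ref{thm:main} is proved in Section \ref{sec:descent}, and Theorems \ref{thm:trop} and \ref{thm:snc} in Section \ref{sec:cells}. Section \ref{sec:arr} returns to hyperplane arrangements.

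\section{Stein Domains and Viterbo Restriction}\label{sec:viterbo}

\subsection{Stein Domains.}
A \textbf{potential} on a compact complex manifold $W$ with boundary is a strictly plurisubharmonic function $\theta$ which has $\partial W$ as its maximal level set and has no critical points there. If a potential exists, $W$ is a \textbf{Stein domain}. With $d^c\theta=-d\theta\circ J$, the form $d^c\theta$ is a Liouville form, and its Liouville field $Z_\theta$ is the gradient of $\theta$ for the K\"ahler form $dd^c\theta$. Potentials form a convex set. By deformation invariance \cite{GPS1}, the categories $\cW(W)$ for different potentials are therefore identified, canonically up to isomorphism of functors.

If $\kappa$ is a function with $\kappa'>0$ and $\kappa''\geq0$, then contracting $dd^c\kappa(\theta)$ with $Z_\theta$ gives
\begin{equation}\label{eq:reparam}
Z_{\kappa(\theta)}=\frac{\kappa'(\theta)}{\kappa'(\theta)+\kappa''(\theta)\,d\theta(Z_\theta)}\,Z_\theta.
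\end{equation}

We write $\rmax$ for a regularized maximum \cite[Lemma I.5.18]{Demailly}. It is smooth, convex and nondecreasing in each argument, its partial derivatives sum to $1$, and $\max\leq\rmax\leq\max+\frac12$. An argument which is smaller than another one by at least $1$ may be omitted, and $\rmax(a)=a$.

\subsection{The Viterbo Functor.}
We use the following result of Ganatra, Pardon and Shende.

\begin{theorem}[{\cite[Section 11.1]{GPS2}}]\label{thm:GPS}
Let $V\subset\Int W$ be an inclusion of Liouville domains. Suppose that $V$ and the cobordism $W\setminus\Int V$ are Weinstein, with properly embedded cocores. Then there is a functor $\cW(W)\to\cW(V)$, invariant under deformation of the Liouville pair, which is the quotient by the cocores of the critical points outside $V$. It sends the remaining cocores to the corresponding cocores of $V$.
\end{theorem}

In their construction, the two categories become partially wrapped Fukaya categories of $\widehat{W}\times\C_{\mathrm{Re}\geq0}$, stopped at the cores of $W$ and of $V$. The cocores become linking disks, and the functor is stop removal. We denote its kernel by $\cK(W,V)$. Since cocores generate \cite{CDGG,GPS2}, we may include $V=\emptyset$, with $\cW(\emptyset)=0$.

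\begin{remark}\label{rem:perturb}
Let $\theta$ be a potential on $W$, and suppose that $Z_\theta$ points outwards along the boundaries of finitely many compact domains $V_j\subset\Int W$. An arbitrarily $C^\infty$-small perturbation makes the critical points nondegenerate and the cocores properly embedded \cite{CE}. By Moser's argument, we may realize it by adding a small exact form to $d^c\theta$, so the symplectic form is unchanged. The Liouville field remains gradient-like and transverse to each $\partial V_j$, so Theorem \ref{thm:GPS} applies to all the $V_j$ at once. The cocores which generate $\cK(W,V_j)$ are disjoint from $V_j$, because the flow cannot enter $V_j$. We make this perturbation whenever we speak of the cocores of $\theta$.
\end{remark}

A \textbf{Runge subdomain} of $W$ is a subset of $\Int W$ which is a regular sublevel set of a strictly plurisubharmonic function on $W$.

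\begin{lemma}\label{lem:runge}
A Runge subdomain $V$ determines a localization $\cW(W)\to\cW(V)$, which is constant in smooth families of such pairs. If $V'\subset\Int V$ is another Runge subdomain of $W$, then $\cK(W,V')$ is the preimage of $\cK(V,V')$.
\end{lemma}

\begin{proof}
Write $V'=\{\psi'\leq0\}$, $V=\{\psi\leq0\}$ and $W=\{\phi\leq0\}$. For small $\epsilon>0$ and then large $M$, the function
\[
\rmax\big(\psi',\,M(\psi+\epsilon),\,M^2(\phi+\epsilon)\big)
\]
is a potential with $V'$ and $V$ as regular sublevel sets. The same construction applies to a single subdomain, and in families. The potentials which have $V$ as a regular sublevel set form a convex set, so Theorem \ref{thm:GPS} gives the first assertion. The two subcategories in the second assertion are both generated by the cocores of the critical points outside $V'$.
\end{proof}

\subsection{A Vanishing Criterion.}
The next lemma is the only place where we use Floer complexes directly.

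\begin{lemma}\label{lem:vanish}
Let $L_1,L_2$ be exact Lagrangians, cylindrical at infinity, in the completion $\widehat{W}_0$ of a Liouville domain $W_0$. Let $G:\widehat{W}_0\to[0,1]$ be a smooth function which vanishes near $W_0$ and equals $1$ outside a compact set. Suppose that no Hamiltonian trajectory of $G$ in $\{G<1\}$, constant or not, meets both $L_1$ and $L_2$. Then $HW^*(L_1,L_2)=0=HW^*(L_2,L_1)$.
\end{lemma}

\begin{proof}
Let $\rho$ be the radial coordinate, with $W_0=\{\rho\leq1\}$. The group $HW^*(L_1,L_2)$ is the direct limit of the groups $HF^*(L_1,L_2;H)$, where $H$ is an affine function of $\rho$ at infinity, of generic slope. These groups depend only on the slope \cite{AS}. Write $\lambda|_{L_i}=df_i$; the functions $f_i$ are bounded. The action of a chord is
\[
\mathcal{A}_H(x)=\int x^*\lambda-\int_0^1H(x(s))\,ds+f_1(x(0))-f_2(x(1)),
\]
and for $H\leq H'$ the continuation map does not increase action.

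Represent a given class in $HF^*(L_1,L_2;H_0)$, where $H_0$ vanishes near the closure of $\{G<1\}$. The chords of $H_0$ have action at most some constant $c_0$. Put $H_1=H_0+aG$ with $a>0$. On $\{G<1\}$ its flow is that of $aG$, so it has no chords from $L_1$ to $L_2$ there. On $\{G=1\}$ we have $dG=0$. Every chord of $H_1$ is therefore a chord of $H_0$ in $\{G=1\}$, and has action at most $c_0-a$.

Since $H_1$ vanishes near $W_0$, there is a Hamiltonian $H_2=k(\rho)\geq H_1$, with $k$ convex, zero on $[0,1]$ and affine of generic slope at infinity. We have $\rho k'-k\geq0$, so all chords of $H_2$ have action at least $-\sup|f_1|-\sup|f_2|$. This bound is independent of $a$. For large $a$, every chord of $H_2$ thus has action greater than that of every chord of $H_1$. The gap persists under small nondegenerate perturbations, so the continuation map from $H_1$ to $H_2$ is zero. The map from $H_0$ to $H_2$ factors through it, so the given class vanishes in the limit. Finally, the hypothesis is symmetric in $L_1$ and $L_2$.
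\end{proof}

\subsection{Orthogonal Kernels.}
The following is a standard form of the Mayer--Vietoris argument of \cite{TT}.

\begin{lemma}\label{lem:orth}
Let $\cK_1,\cK_2$ be thick subcategories of an idempotent complete pretriangulated category $\cC$, with no nonzero morphisms between them in either direction. Let $\cK_{12}$ be the thick subcategory which they generate. Then
\[
\cC\simeq\cC/\cK_1\times_{\cC/\cK_{12}}\cC/\cK_2,
\]
and every localizing invariant takes this square to a Cartesian square.
\end{lemma}

\begin{proof}
Pass to module categories, and identify modules over a quotient with the right orthogonal of the kernel. For $i\in\{1,2,12\}$ there is a localization triangle $\gamma_iA\to A\to\pi_iA$, where $\gamma_iA$ lies in the localizing subcategory generated by $\cK_i$. Objects of $\cK_1$ and $\cK_2$ are compact, so the two localizing subcategories are still orthogonal. Hence $\gamma_{12}=\gamma_1\oplus\gamma_2$, and $A\simeq\pi_1A\times_{\pi_{12}A}\pi_2A$. This proves full faithfulness.

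Given a compatible triple $(A_1,A_2,A_{12})$, put $A=A_1\times_{A_{12}}A_2$. The fibre of $A\to A_1$ is $\gamma_{12}A_2=\gamma_1A_2$, so $\pi_1A\simeq A_1$. Likewise $\pi_2A\simeq A_2$. If the members of the triple are compact, then $\operatorname{Hom}(A,-)$ is a finite limit of functors which preserve direct sums, so $A$ is compact. For the last assertion, the localizations $\cC\to\cC/\cK_1$ and $\cC/\cK_2\to\cC/\cK_{12}$ have the same kernel $\cK_1$.
\end{proof}

\section{Symplectic Geometry of Degenerations}\label{sec:geometry}

From now on we put $\hbar=1/|\log t|$, which tends to $0$ with $t$.

\subsection{Weierstrass Domains.}\label{ss:weier}
For a generating set $F$, the function
\[
\phi_F=\tfrac12\log\Big(1+\sum_{f\in F}|f|^2\Big)
\]
is exhausting and strictly plurisubharmonic on $X_t$.

\begin{lemma}\label{lem:crit}
There are constants $R_F$ and $0<\epsilon_F<c_F$ such that, for all small $t$, the function $\phi_F|_{X_t}$ has no critical value in $[R_F,\epsilon_F/\hbar]\cup[c_F/\hbar,\infty)$.
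\end{lemma}

\begin{proof}
The pairs $(t,c)$ for which $c$ is a critical value of $1+\sum|f|^2$ on $X_t$ form a semialgebraic set with finite fibres over $t$. For small $t>0$ this set is a finite union of graphs of semialgebraic functions. Each of them is asymptotic to $at^{-b}$ for some $a>0$ and $b\geq0$.
\end{proof}

Fix a generating set $F_0$. For $c\geq c_{F_0}$, the completion of the Stein domain $\{\hbar\phi_{F_0}\leq c\}$ is $X_t$ with its usual Liouville structure. These domains vary smoothly with $c$ and with small $t>0$. We use this to identify all their Fukaya categories with a single category, denoted by $\cW(X)$.

\begin{definition}
A \textbf{Runge family} $V$ consists of domains $V_t=\{\psi_t\leq0\}\subset X_t$ for all small $t>0$. Here $\psi_t$ is a smooth family of strictly plurisubharmonic functions on $X_t$ with $0$ as a regular value, and $\hbar\phi_{F_0}$ is required to be bounded on $V_t$, uniformly in $t$. We write $V'\Subset V$ if $V'_t\subset\Int V_t$ for all small $t$.
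\end{definition}

By Lemma \ref{lem:runge}, a Runge family determines a thick subcategory $\cK(V)\subset\cW(X)$, independent of $t$, with $\cW(X)/\cK(V)\simeq\cW(V_t)$. If $V'\Subset V$, then $\cK(V)\subset\cK(V')$, and under this equivalence
\begin{equation}\label{eq:nested}
\ker\big(\cW(X)/\cK(V)\to\cW(X)/\cK(V')\big)=\cK(V_t,V'_t).
\end{equation}

For $0<\epsilon\leq\epsilon_F$, the domains $V_F^\epsilon=\{\hbar\phi_F\leq\epsilon\}$ form a Runge family. The boundedness condition holds because the elements of $F_0$ are polynomials in those of $F$, with coefficients meromorphic at $t=0$. By Lemma \ref{lem:crit}, the subcategory
\[
\cK_F:=\cK(V_F^\epsilon)
\]
is independent of $\epsilon$, and $\cW(X)/\cK_F\simeq\cW(U(F)_t)$. Consequently,
\begin{equation}\label{eq:squeeze}
V_F^{\epsilon'}\Subset V\Subset V_F^{\epsilon}\quad\Longrightarrow\quad\cK(V)=\cK_F.
\end{equation}
Lemma \ref{lem:crit} also gives $\cK_F=0$ for $F=t^kF_0$ with $k>c_{F_0}$.

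\subsection{Models and Skeleta.}
For a finite set $G\subset\mathcal{O}(X)$ without common zeros, let $[G]$ be the corresponding map from $X$ to projective space.

\begin{definition}
A \textbf{model} consists of a smooth variety $\cX\supset X$, projective over $C$, and finite sets $G_1,\dots,G_q\subset\mathcal{O}(X)$, each without common zeros, such that:
\begin{enumerate}[(i)]
\item $\cX\setminus X=B_1\cup\dots\cup B_N$ is a simple normal crossing divisor;
\item each $G_a$ generates a line bundle $\mathcal{O}(\sum_iu_{ai}B_i)$ on $\cX$, so that $[G_a]$ extends to $\cX$;
\item the linear map $u=(u_{ai}):\R^N\to\R^q$ is injective, and some $[G_a]$ is an immersion of $\cX$;
\item $G_1=\{1\}\cup F$ for a generating set $F$.
\end{enumerate}
\end{definition}

Any finite list of sets $G_a$ which satisfies (iv) can be extended to a model. Take the closure of $X$ in the product of $C$ and the projective spaces, and apply Hironaka's theorem to obtain (i) and (ii), blowing up only outside $X$. A large multiple of $\sum_{a,i}u_{ai}B_i$, minus a suitable exceptional divisor, is ample. Ampleness is an open condition, so the very ample divisors supported on $\bigcup B_i$ span $\R^N$. Choose $N$ independent ones, and add to the list a generating set of sections of each which defines an immersion. This gives (iii).

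Fix a model. We work over a small closed disc around $0\in C$, over which $\cX$ is compact. Let $e_i$ be the canonical section of $\mathcal{O}(B_i)$, choose Hermitian metrics, and put $r_i=-\log\|e_i\|$. Write $\operatorname{div}(t)=\sum m_iB_i$, and trivialize $\bigotimes\mathcal{O}(B_i)^{m_i}$ so that $\prod e_i^{m_i}=t$. We call $i$ \textbf{vertical} if $m_i>0$. Then
\begin{equation}\label{eq:ell}
\ell_a:=\tfrac12\log\sum_{g\in G_a}|g|^2=\sum_iu_{ai}r_i+g_a,\qquad -\log|t|=\sum_im_ir_i+g_0,
\end{equation}
where $g_0,\dots,g_q$ are smooth on $\cX$. The forms $\Omega_a=dd^c\ell_a$ extend to smooth semipositive forms on $\cX$, and their sum is K\"ahler. Define
\[
\Lambda_t=\hbar(\ell_1,\dots,\ell_q):X_t\to\R^q.
\]
For each $I$ which contains a vertical index and satisfies $B_I:=\bigcap_{i\in I}B_i\neq\emptyset$, define the cell
\[
\Gamma_I=u\big(\{\xi\in\R^I_{>0}\mid\langle m,\xi\rangle=1\}\big).
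\]
The \textbf{skeleton} $\Gamma\subset\R^q$ is the union of these cells, and the sets $\overline{\Gamma}_I$ are its \textbf{closed cells}. We write $y_a$ for the coordinates on $\R^q$. If $G_a=\{1\}\cup F$ with $F$ a generating set, then $u_{ai}\geq0$, with strict inequality when $i$ is not vertical. In that case $y_a$ is nonnegative and proper on $\Gamma$.

\begin{lemma}\label{lem:skeleton}
\begin{enumerate}[(i)]
\item The image of $\Lambda_t$ lies within distance $O(\hbar)$ of $\Gamma$.
\item The map $\trop:X(\KK)\to\R^q$ with components $-\min_{g\in G_a}\val g(x)$ has image $\Gamma\cap\mathbb{Q}^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness there is an $R$ such that, at every point, $r_i\geq-R$ for all $i$ and the set $I=\{i\mid r_i>R\}$ satisfies $B_I\neq\emptyset$. On $X_t$ we have $\langle m,\hbar r\rangle=1+O(\hbar)$, so $I$ contains a vertical index when $t$ is small. Replace the coordinates of $\hbar r$ outside $I$ by zero, and rescale the vertical ones to achieve $\langle m,\cdot\rangle=1$. This moves $\hbar r$ by $O(\hbar)$ and proves (i).

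A point $x\in X(\KK)$ extends to an arc in $\cX$, and $\trop(x)=u((\val e_i(x))_i)\in\Gamma$. Conversely, near a general point of $B_I$ there are coordinates with $B_i=\{z_i=0\}$ and $t=\prod_{i\in I}z_i^{m_i}$. For rational $\xi$, the arc with $z_i=t^{\xi_i}$ for $i\in I$ and the other coordinates constant is sent to $u(\xi)$.
\end{proof}

\subsection{Admissible Potentials.}

\begin{definition}
A smooth function $\Psi:\R^q\to\R$ is \textbf{admissible} if its first partial derivatives are positive, its Hessian is positive definite, and the sets $\{\Psi\leq c\}\cap\{\dist(\cdot,\Gamma)\leq1\}$ are compact.
\end{definition}

An example is $\Psi_0=\sum_ae^{y_a}$. Admissibility is preserved by positive linear combinations, by $\rmax$, by adding constants, and by adding a sufficiently small multiple of a given compactly supported function. We write $\psi=\Psi\circ\Lambda_t$, and use the corresponding lower case letter for other admissible functions in the same way. For small $t$, the function $\psi$ is exhausting by Lemma \ref{lem:skeleton}(i). It is strictly plurisubharmonic because
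\begin{equation}\label{eq:kahler}
\hbar^{-1}dd^c\psi=\sum_a\partial_a\Psi\;\Omega_a+\hbar\sum_{a,b}\partial_a\partial_b\Psi\;d\ell_a\wedge d^c\ell_b.
\end{equation}

\begin{lemma}\label{lem:gradient}
Let $\Psi$ range over a line segment of admissible functions. Let $\delta_0\geq0$, and suppose that $|\min_{\overline{\Gamma}_I}\Psi|>\delta_0$ for all $I$ and all $\Psi$ in the segment. Then there is a constant $c_1$ such that, for all small $t$,
\[
Z_\psi\neq0\quad\text{and}\quad|d\Lambda_t(Z_\psi)|\leq c_1\,d\psi(Z_\psi)\qquad\text{on }\{|\psi|\leq\delta_0\}.
\]
\end{lemma}

\begin{proof}
Use the metric defined by \eqref{eq:kahler}, for which $Z_\psi$ is the gradient of $\hbar^{-1}\psi$. The images under $\Lambda_t$ of the sets in question lie in a fixed compact set. We first claim that $|Z_\psi|\geq c\,\hbar^{-1/2}$ for some $c>0$.

Otherwise there are $t_k\to0$, functions in the segment, and points $x_k\in X_{t_k}$ at which $|\psi|\leq\delta_0$ and $\hbar^{1/2}|Z_\psi|\to0$. After passing to a subsequence, the functions converge to some $\Psi$, the points converge to $x\in\cX$, and $\Lambda_{t_k}(x_k)\to y\in\Gamma_I$. Since $u$ is injective, $\hbar r_i(x_k)$ has a positive limit for each $i\in I$. In particular $x\in B_I$.

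We have $|\Psi(y)|\leq\delta_0$, so $y$ does not minimize $\Psi$ on $\overline{\Gamma}_I$. By convexity, there is $\xi\in\R^I$ with $\langle m,\xi\rangle=0$ and $d\Psi_y(u\xi)>0$. Choose coordinates at $x$ in which the components through $x$ are $B_i=\{z_i=0\}$ and $t=\prod z_i^{m_i}$. The vector field
\[
v=-\sum_{i\in I}\xi_i|z_i|\,\partial_{|z_i|}
\]
is tangent to the fibres. At $x_k$, its length in a fixed metric on $\cX$ is exponentially small in $1/\hbar$. By \eqref{eq:ell}, we have $d\ell(v)\to u\xi$ and $d^c\ell(v)\to0$. Thus $|v|=O(\hbar^{1/2})$ by \eqref{eq:kahler}, whereas $\hbar^{-1}d\psi(v)\to d\Psi_y(u\xi)>0$. This contradiction proves the claim.

Formula \eqref{eq:kahler} also gives $|d\ell(Z_\psi)|\leq c'\hbar^{-1/2}|Z_\psi|$. Hence
\[
|d\Lambda_t(Z_\psi)|\leq c'\hbar^{1/2}|Z_\psi|\leq(c'/c)\,\hbar|Z_\psi|^2=(c'/c)\,d\psi(Z_\psi).\qedhere
\]
\end{proof}

\subsection{Commuting Functions.}
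The following is the main geometric input of the paper.

\begin{proposition}\label{prop:commute}
Let $\Theta$ be admissible, let $D\subset\R^q$ be compact, and let $\eta>0$. For all small $t$ there is a smooth map $\mu$ from a neighbourhood of $\Lambda_t^{-1}(D)$ in $X_t$ to $\R^q$, such that $|\mu-\Lambda_t|<\eta$ and the components of $\mu$ Poisson commute for $dd^c(\Theta\circ\Lambda_t)$.
\end{proposition}

\begin{proof}
We embed $X_t$ in a K\"ahler manifold with a torus action, and move it slightly so that it becomes locally invariant under suitable subtori. Let $D'$ be the closed $1$-neighbourhood of $D$, and put $\varepsilon=\exp(-\hbar^{-1/2})$. Note that $\varepsilon$ tends to zero faster than every power of $\hbar$. All constants below are independent of $t$.

\step{Step 1: the ambient manifold.}
Let $p:\mathcal{T}\to\cX$ be the principal $(\C^*)^N$-bundle of tuples $(\zeta_i)$ of nonzero vectors in the line bundles $\mathcal{O}(B_i)$. Put
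\[
\tilde{r}_i=-\log\|\zeta_i\|,\qquad\tilde{\ell}_a=\sum_iu_{ai}\tilde{r}_i+p^*g_a,\qquad\tilde{\Lambda}=\hbar\tilde{\ell},\qquad\tilde{t}=\prod_i\zeta_i^{m_i}.
\]
Over $X$ the difference $\tilde{\ell}_a-p^*\ell_a$ is pluriharmonic, so $dd^c\tilde{\ell}_a=p^*\Omega_a$ everywhere. The form
\[
\omega_0=\sum_a\big(p^*\Omega_a+d\tilde{\ell}_a\wedge d^c\tilde{\ell}_a\big)
\]
is $(\C^*)^N$-invariant, and it is positive because $u$ is injective. We measure lengths with its Hermitian metric. As in \eqref{eq:kahler}, the K\"ahler form $\tilde{\omega}=\hbar^{-1}dd^c(\Theta\circ\tilde{\Lambda})$ satisfies
\begin{equation}\label{eq:compare}
c\,\hbar\,\omega_0\leq\tilde{\omega}\leq c'\omega_0
\end{equation}
on the compact set $\tilde{\Lambda}^{-1}(D')$.

The compact torus preserves $\tilde{\Lambda}$, and hence the primitive $\sum_a\partial_a\Theta\,d^c\tilde{\ell}_a$ of $\tilde{\omega}$. Contracting with this primitive shows that the rotation with speed $\xi\in\R^N$ is generated, up to sign, by the Hamiltonian
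\begin{equation}\label{eq:moment}
d\Theta_{\tilde{\Lambda}}(u\xi).
\end{equation}

\step{Step 2: moving the fibre.}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $s\in[0,1]$, define sections of $p^*\mathcal{O}(B_i)$ and a subset of $\mathcal{T}$ by
\[
\Xi_{s,i}=p^*e_i-\big(1-s+s\chi(\tilde{r}_i-\hbar^{-1/2})\big)\zeta_i,\qquad\cY_s=\{\Xi_s=0,\ \tilde{t}=t\}.
\]
Then $\cY_0$ is the graph of $(e_i)$ over $X_t$. On it, $\tilde{\Lambda}$ restricts to $\Lambda_t$, and $\tilde{\omega}$ restricts to a constant multiple of the given symplectic form.

Let $\mathcal{D}_s=(\nabla\Xi_s,d\log\tilde{t})$, where $\nabla$ is the Chern connection. The section $\Xi_{s,i}$ differs from $\Xi_{0,i}$ only where $\|\zeta_i\|\leq\varepsilon$. The quantities $|d\tilde{r}_i|$ and $\|\nabla\zeta_i\|/\|\zeta_i\|$ are invariant under $(\C^*)^N$, hence bounded. Therefore
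\begin{equation}\label{eq:error}
\|\Xi_s-\Xi_0\|+\|\partial_s\Xi_s\|+\|\mathcal{D}_s-\mathcal{D}_0\|=O(\varepsilon).
\end{equation}

The map $\mathcal{D}_0$ is complex linear. We claim that along $\cY_s$ it has a uniformly bounded right inverse. In the splitting $p^*T\cX\oplus\C^N$ of the tangent bundle given by the connections,
\[
\mathcal{D}_0(v,\xi)=\big((\nabla_ve_i-\xi_i\zeta_i)_i,\ \langle m,\xi\rangle+\alpha(v)\big),
\]
where $\alpha$ is a fixed smooth $1$-form on $\cX$. This formula extends continuously to points at which some $\zeta_i$ vanish. Consider a point $x$ of the central fibre with $\zeta_i=e_i(x)$, and let $I=\{i\mid x\in B_i\}$. The components indexed by $I$ can be prescribed by choosing $v$, since the $B_i$ are transverse. Those indexed by $j\notin I$ can then be prescribed using $\xi_j$, and the last component using $\xi_i$ for a vertical $i\in I$. Thus $\mathcal{D}_0$ is surjective on this compact set of points. On $\cY_s$ we have $\|\Xi_0\|=O(\varepsilon)$ and $|t\circ p|\leq|\tilde{t}|$, so $\cY_s$ approaches that compact set as $t\to0$. The claim follows.

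By \eqref{eq:error}, the $\cY_s$ form a smooth family of submanifolds, with normal velocity $O(\varepsilon)$, whose tangent spaces make an angle $O(\varepsilon)$ with the complex subspaces $\ker\mathcal{D}_0$. By \eqref{eq:compare}, they are symplectic in $\tilde{\Lambda}^{-1}(D')$. Moreover, the representative $v_s$ of the velocity which is $\tilde{\omega}$-orthogonal to $\cY_s$ has length $O(\hbar^{-1/2}\varepsilon)$. Its flow $\iota_s$ is therefore defined up to time $1$ near $\Lambda_t^{-1}(D)\subset\cY_0$, and it changes $\tilde{\Lambda}$ by $o(1)$. Since $\tilde{\omega}(v_s,\cdot)$ vanishes on $\cY_s$, Cartan's formula shows that $\iota_s^*\tilde{\omega}$ is constant. Hence $\iota_1$ is an open symplectic embedding into $\cY_1$.

\step{Step 3: functions adapted to the skeleton.}
Let $E=u(m^\perp)$, and let $E^I=u(m^\perp\cap\R^I)$ be the tangent space of $\Gamma_I$. Define $\nu:\R^q\to E^*$ by $\nu(y)=d\Theta_y|_E$. The skeleton lies in a translate of $E$. By strict convexity, $\nu$ embeds $\Gamma$, and the composite $\Gamma_I\to E^*\to(E^I)^*$ is an open embedding.

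Let $\mathcal{S}$ be the sheaf on $\Gamma$ of germs, along $\nu(\Gamma)$, of smooth functions on $E^*$ which factor through $(E^I)^*$ near each point of $\nu(\Gamma_I)$. The condition at one point implies the condition at nearby points, since $E^I\subset E^{I'}$ for $I\subset I'$. The restriction of $\mathcal{S}$ to $\Gamma_I$ is therefore the sheaf of all smooth functions on $\Gamma_I$.

Each coordinate $y_a$ can be approximated within $\eta/2$ by a section of $\mathcal{S}$. We construct it by induction on the dimension of the cells. A section over the union of the cells of dimension less than $j$ extends to a neighbourhood, where the estimate persists. On each cell of dimension $j$, use a partition of unity to interpolate between this extension near the boundary and $y_a$ itself.

Representing these sections near the compact set $\nu(\Gamma\cap D')$ gives a smooth map $h:E^*\to\R^q$. By compactness, there are $c>0$ and finitely many open sets $O\subset\R^q$ covering $\Gamma\cap D'$, each labelled by an index set $I$, such that
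\begin{equation}\label{eq:charts}
|h\circ\nu-\mathrm{id}|<\eta/2\ \text{ on }O,\qquad dh_a\in E^I\ \text{ on }\nu(O),\qquad\xi_i\geq c\ \text{ if }i\in I,\ \dist(u\xi,O)\leq c.
\end{equation}

\step{Step 4: commutativity.}
On $\cY_1$ we have $\tilde{r}_i\leq r_i\circ p$, with equality unless $\tilde{r}_i>\hbar^{-1/2}$. We also have $\langle m,\hbar\tilde{r}\rangle=1+O(\hbar)$. The proof of Lemma \ref{lem:skeleton}(i), with threshold $\hbar^{-1/2}$, shows that $\tilde{\Lambda}(\cY_1)$ lies within $O(\hbar^{1/2})$ of $\Gamma$. Thus every point $z$ in the image of $\iota_1$ has $\tilde{\Lambda}(z)$ in one of the sets $O$. Let $I$ be its label.

For $i\in I$, \eqref{eq:charts} gives $\tilde{r}_i(z)\geq c/\hbar>\hbar^{-1/2}+1$. Near $z$, these $\zeta_i$ therefore enter the equations of $\cY_1$ only through $\tilde{t}$. So the rotations with speed in $m^\perp\cap\R^I$ are tangent to $\cY_1$ at $z$.

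Put $\tilde{\mu}=h\circ\nu\circ\tilde{\Lambda}$. By \eqref{eq:moment} and \eqref{eq:charts}, the Hamiltonian vector field of $\tilde{\mu}_a$ at $z$ is such a rotation. Being tangent to $\cY_1$, it is also the Hamiltonian vector field of $\tilde{\mu}_a|_{\cY_1}$. It annihilates the invariant functions $\tilde{\mu}_b$. Hence $\mu=\tilde{\mu}\circ\iota_1$ has the required properties.
\end{proof}

\section{Convex Sets and Descent}\label{sec:descent}

\subsection{Convex Subsets of the Skeleton.}
We continue to work with a fixed model.

\begin{definition}
A compact set $P\subset\Gamma$ is \textbf{convex} if, for every $y\in\Gamma\setminus P$, some admissible function is negative on $P$ and positive at $y$. A \textbf{defining function} for $P$ is an admissible function which is negative on $P$ and positive on every closed cell disjoint from $P$.
\end{definition}

Intersections of convex sets are convex. Suppose that $h$ is a maximum of finitely many smooth convex functions $h_j$, each nondecreasing in every variable. Then $\Gamma\cap\{h\leq0\}$ is convex whenever it is compact, as one sees from the functions $e^{h_j}+\epsilon\Psi_0-c$.

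If $O\subset\R^q$ is an open neighbourhood of a convex set $P$, there is an admissible function which is negative on $P$ and greater than $1$ on $\Gamma\setminus O$. Indeed, for large $c$ the function $\Psi_0-c$ is negative on $P$ and positive outside a compact subset of $\Gamma$. Finitely many further functions take care of the rest of $\Gamma\setminus O$, and we apply $\rmax$ to large multiples of all of these. In particular, defining functions exist.

By Lemma \ref{lem:gradient}, a defining function $\Psi$ gives a Runge family $V(\Psi)=\{\psi\leq0\}$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}[(i)]
\item The subcategory $\cK_P:=\cK(V(\Psi))$ does not depend on the defining function $\Psi$ for $P$.
\item If $P'\subset P$ are convex, then $\cK_P\subset\cK_{P'}$. Equality holds if $P$ and $P'$ meet the same closed cells.
\item Let $h$ be a maximum of finitely many affine functions with nonnegative linear coefficients, whose sublevel sets on $\Gamma$ are compact. If $F$ is a generating set and $\hbar\phi_F-h\circ\Lambda_t\to0$ uniformly, then $\cK_F=\cK_P$ for $P=\Gamma\cap\{h\leq0\}$.
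\end{enumerate}
\end{lemma}

\begin{proof}
The segment between two defining functions consists of defining functions. For small $t$, Lemma \ref{lem:gradient} shows that it gives a smooth family of Runge subdomains. Lemma \ref{lem:runge} then proves (i).

For (ii), choose a defining function $\Psi'$ for $P'$ with $\Gamma\cap\{\Psi'\leq0\}\subset\{\Psi<0\}$. Then $V(\Psi')\Subset V(\Psi)$ by Lemma \ref{lem:skeleton}(i). If the two sets meet the same closed cells, then $\Psi$ is itself a defining function for $P'$.

For (iii), choose $\Psi$ with $\Gamma\cap\{\Psi\leq0\}\subset\{h<\epsilon_F\}$, and then $\epsilon'>0$ with $\Gamma\cap\{h\leq\epsilon'\}\subset\{\Psi<0\}$. Lemma \ref{lem:skeleton}(i) gives $V_F^{\epsilon'}\Subset V(\Psi)\Subset V_F^{\epsilon_F}$, so \eqref{eq:squeeze} applies.
\end{proof}

Put $\cW(P)=\cW(X)/\cK_P$. As these are quotients of one category, they form a contravariant functor on the poset of convex sets. We have $\cW(\emptyset)=0$.

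\subsection{Covers by Two Sets.}

\begin{proposition}\label{prop:two}
Suppose that $P_1$, $P_2$ and $P=P_1\cup P_2$ are convex, and put $P_{12}=P_1\cap P_2$. The kernels of $\cW(P)\to\cW(P_1)$ and $\cW(P)\to\cW(P_2)$ are mutually orthogonal, and together they generate the kernel of $\cW(P)\to\cW(P_{12})$.
\end{proposition}

\begin{proof}
We first make a sequence of choices on $\R^q$, and only afterwards take $t$ small. The index $i$ always lies in $\{1,2\}$.

\step{Step 1: compatible defining functions.}
Choose open neighbourhoods $O_i$ of $P_i$ such that $O_1$, $O_2$ and $O_1\cap O_2$ meet only those closed cells which meet $P_1$, $P_2$ and $P_{12}$, respectively. Choose admissible functions $\Phi_i$ which are negative on $P_i$ and greater than $1$ on $\Gamma\setminus O_i$. Then choose a defining function $\Psi$ for $P$, and $0<\eta_0\leq1$, such that
\[
D:=\{\Psi\leq1\}\cap\{\dist(\cdot,\Gamma)\leq\eta_0\}\subset\{\Phi_1<0\}\cup\{\Phi_2<0\}.
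\]
The compact sets $S_i=D\cap\{\Phi_i\geq0\}$ are disjoint. For $M_0>1+\sup_D|\Psi|$, put
\[
\Psi_i=\rmax\big(\Psi,M_0(2\Phi_i-1)\big),\qquad\Psi_{12}=\rmax\big(\Psi,M_0(2\Phi_1-1),M_0(2\Phi_2-1)\big).
\]
On $D\setminus S_i$, the argument involving $\Phi_i$ may be omitted. Hence
\begin{equation}\label{eq:sides}
\Psi_1=\Psi,\ \Psi_{12}=\Psi_2\ \text{ on }D\setminus S_1,\qquad\Psi_2=\Psi,\ \Psi_{12}=\Psi_1\ \text{ on }D\setminus S_2.
\end{equation}
In particular $\Psi\leq\Psi_i\leq\Psi_{12}$ on $D$. Moreover, $\Psi_1$, $\Psi_2$ and $\Psi_{12}$ are defining functions for $P_1$, $P_2$ and $P_{12}$.

Choose $\delta_0>0$ so that each of the four defining functions is less than $-\delta_0$ on its convex set and greater than $\delta_0$ on the closed cells disjoint from that set. Lemma \ref{lem:gradient} applies to all four. Let $c_1$ be the constant which it gives for $\Psi$. Choose smooth functions $\beta_i:\R^q\to[0,1]$ with disjoint compact supports, with $\beta_i=1$ near $S_i$. Finally, choose $\delta>0$ such that
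\begin{equation}\label{eq:delta}
4\delta\leq\delta_0,\qquad4\delta c_1\sup|d\beta_i|<1.
\end{equation}
For small $t$, put
\[
W=\{\psi\leq0\},\qquad A_i=\{\psi_i\leq-\tfrac32\delta\},\qquad A=\{\psi_{12}\leq-4\delta\}.
\]
Then $\Lambda_t(W)\subset\Int D$. By \eqref{eq:nested} and Lemma \ref{lem:convex}(i), the three kernels in the statement are $\cK(W,A_1)$, $\cK(W,A_2)$ and $\cK(W,A)$.

\step{Step 2: two potentials.}
Define admissible functions
\[
\Theta_i=\rmax\big(\Psi_{12},\ M(\Psi_i+2\delta),\ M^2(\Psi+\delta)\big).
\]
For large $M$, the following hold on $D$.
\begin{enumerate}[(a)]
\item Where $\Psi_{12}\leq-3\delta$, we have $\Theta_i=\Psi_{12}$.
\item Where $\Psi\geq-\frac34\delta$, we have $\Theta_i=M^2(\Psi+\delta)$.
\item The first argument may be omitted where $\Psi_i\geq-\frac74\delta$, and the third where $\Psi_i\leq-\frac54\delta$.
\item Outside $S_1\cup S_2$, we have $\Theta_1=\Theta_2=\kappa(\Psi)$, with $\kappa'>0$ and $\kappa''\geq0$.
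\end{enumerate}
By (a)--(c) and Lemma \ref{lem:gradient}, $\theta_i$ is a potential on $W$ which has $A$ and $A_i$ as regular sublevel sets, at the levels $-4\delta$ and $M\delta/2$.

\step{Step 3: subdomains adapted to both potentials.}
Put $b_i=\beta_i\circ\Lambda_t$ and
\[
v_i=\psi_i+\tfrac14\delta+\tfrac{15}{4}\delta\,b_i,\qquad V_i=\{v_i\leq0\}.
\]
Then $A\subset V_i\subset\Int W$. We claim that near $\{v_i=0\}$ we have $\theta_1=\theta_2$, and that their Liouville field $Z$ satisfies $dv_i(Z)>0$. Take $i=1$. There are three cases.

Near a point lying over $S_1$, we have $v_1=\psi_{12}+4\delta$, and the claim follows from (a). Near a point lying over $S_2$, we have $v_1=\psi+\frac14\delta$, and it follows from (b). At any other point of $\{v_1=0\}$, we have $\psi_1=\psi\in[-4\delta,0]$. By (d) and \eqref{eq:reparam}, the field $Z$ is a positive multiple of $Z_\psi$ there. By Lemma \ref{lem:gradient} and \eqref{eq:delta},
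\[
dv_1(Z_\psi)\geq\big(1-4\delta c_1\sup|d\beta_1|\big)\,d\psi(Z_\psi)>0.
\]
This proves the claim. Thus $V_1$ and $V_2$ are Liouville subdomains throughout the linear homotopy from $\theta_1$ to $\theta_2$. By Theorem \ref{thm:GPS}, the kernels $\cK(W,V_i)$ may be computed with either potential.

\step{Step 4: identifying the kernels.}
We claim that $\theta_1$ has no critical point in the symmetric difference of $V_1$ and $A_1$. There $\psi_1\in[-4\delta,0]$, so $d\psi_1\neq0$. It suffices to show that $\theta_1$ is locally a function of $\psi_1$ with positive derivative.

Over $S_1$, points of the symmetric difference satisfy $\psi_1\leq-\frac32\delta$. The third argument of $\theta_1$ may then be omitted, and the first equals $\psi_1$ by \eqref{eq:sides}. Over $S_2$, they satisfy $\psi_1>-\frac32\delta$. The first argument may then be omitted, and $\psi=\psi_1$. Elsewhere, (d) applies. This proves the claim, and the same argument applies to $\theta_2$. By Remark \ref{rem:perturb},
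\[
\cK(W,A_i)=\cK(W,V_i).
\]

From now on we use the potential $\theta_1$. Over $S_i$, the sets $V_i$ and $A$ coincide. A point of $(V_1\cap V_2)\setminus A$ therefore lies over neither $S_1$ nor $S_2$, and it has $\psi\in[-4\delta,0]$. By (d), it is not critical. So a critical point lies outside $A$ exactly when it lies outside $V_1$ or outside $V_2$. Hence $\cK(W,V_1)$ and $\cK(W,V_2)$ generate $\cK(W,A)$.

\step{Step 5: orthogonality.}
By Remark \ref{rem:perturb}, it remains to show that cocores $L_1$ and $L_2$ with $L_i\cap V_i=\emptyset$ are orthogonal. Choose $\eta>0$ so that $2\eta<\dist(\supp\beta_1,\supp\beta_2)$, and so that $|\Psi(y)-\Psi(y')|<\delta/20$ whenever $y\in D$ and $|y-y'|<\eta$. Let $\mu$ be the map which Proposition \ref{prop:commute} provides for $\Theta_1$, $D$ and $\eta$.

Let $g:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-0.4\delta]$ and to $1$ on $[-0.35\delta,\infty)$. The function $G=g\circ\Psi\circ\mu$ vanishes near $W_0=\{\psi\leq-\delta/2\}$ and equals $1$ where $\psi\geq-\delta/4$. Extend it by $1$ to the completion of $W$. By (b), this is also the completion of $W_0$.

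A point with $\psi<-\delta/4$ and $b_i=0$ lies in $V_i$, by \eqref{eq:sides}. Therefore $\Lambda_t$ maps $L_i\cap\{G<1\}$ into $\supp\beta_i$. By the choice of $\eta$, the sets $\mu(L_1\cap\{G<1\})$ and $\mu(L_2\cap\{G<1\})$ are disjoint. The Hamiltonian flow of $G$ preserves $\mu$, since the components of $\mu$ commute. Lemma \ref{lem:vanish} now completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}\label{ss:proof}
Let $\mathcal{F}(P)$ denote either $\cW(P)$ or the value on $\cW(P)$ of a fixed localizing invariant. For a cover $\{P_j\}$, write $P_J=\bigcap_{j\in J}P_j$.

\begin{theorem}\label{thm:convex}
If $P=P_1\cup\dots\cup P_k$ and all these sets are convex, then $\mathcal{F}(P)\simeq\holim_{J\neq\emptyset}\mathcal{F}(P_J)$.
\end{theorem}

\begin{proof}
Choose admissible functions $\Phi_j$ which are negative on $P_j$, and put $Q_j=P\cap\{\Phi_j\leq0\}$. We can make the $Q_j$ so small that $Q_J$ and $P_J$ meet the same closed cells for every $J$. By Lemma \ref{lem:convex}(ii), it suffices to treat the cover $\{Q_j\}$.

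Call a convex set $R\subset P$ \textbf{good} if $\mathcal{F}(R)\to\holim_J\mathcal{F}(R\cap Q_J)$ is an equivalence. If $R\subset Q_j$ for some $j$, then $R$ is good, because all edges of the cube in the $j$-th direction are identities. If $R=R'\cup R''$ is convex and $R'$, $R''$, $R'\cap R''$ are good, then $R$ is good. Indeed, Proposition \ref{prop:two} and Lemma \ref{lem:orth} apply to this cover of $R$ and to its intersection with every $Q_J$, and limits commute with limits.

Choose smooth functions $\beta_j\geq0$ with compact support in $\{\Phi_j<0\}$, such that $\sum\beta_j=1$ on $P$. For small $\epsilon>0$, all the functions $\Psi_0-\epsilon(\beta_1+\dots+\beta_j)$ are admissible. Hence the sets
\[
R_{c,j}=P\cap\{\Psi_0\leq c+\epsilon(\beta_1+\dots+\beta_j)\},\qquad c\in\R,\quad0\leq j\leq k,
\]
are convex. They satisfy
\[
R_{c,j}=R_{c,j-1}\cup(R_{c,j}\cap Q_j),\qquad R_{c,k}=R_{c+\epsilon,0}.
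\]
By the two properties above, if $R_{c,j-1}$ is good, then so is $R_{c,j}$. The set $R_{0,0}$ is empty, hence good, and $R_{c,0}=P$ for large $c$. After finitely many steps we conclude that $P$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given finitely many generating sets $F$, choose a model whose list contains each $\{1\}\cup F$. Let $y_F$ be the corresponding coordinate and put $P_F=\Gamma\cap\{y_F\leq0\}$. By Lemma \ref{lem:convex}(iii), $\cK_F=\cK_{P_F}$. Applied to $h=\max_{j\in J}y_{F_j}$, the same lemma shows that the generating set $\bigcup_{j\in J}F_j$ corresponds to $\bigcap_{j\in J}P_{F_j}$.

We have $U(F)=\trop^{-1}(P_F)$, and rational points are dense in $P_F$. By Lemma \ref{lem:skeleton}(ii), an inclusion $U(F)\subset\bigcup_jU(F_j)$ implies $P_F\subset\bigcup_jP_{F_j}$. In particular, $U(F)\subset U(F')$ implies $\cK_{F'}\subset\cK_F$. So $\cK_U:=\cK_F$ depends only on $U=U(F)$, and we define $\cW(U)=\cW(X)/\cK_U$. Section \ref{ss:weier} shows that $\cW(U)\simeq\cW(U_t)$, and that $\cK_U=0$ as soon as $U$ contains $U(t^kF_0)$ for some $k>c_{F_0}$. Finally, a cover by Weierstrass domains gives a cover by convex sets, to which Theorem \ref{thm:convex} applies.
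\end{proof}

\section{Gluing over Polyhedral Complexes}\label{sec:cells}

\subsection{Stalks and Cells.}
We first identify the category of a domain with smooth reduction.

\begin{lemma}\label{lem:smooth}
Let $C'\to C$ be obtained by extracting a root of $t$. Let $Y'$ be an affine variety, smooth over $C'$, which agrees with the pullback of $X$ away from $0$. Suppose that a Weierstrass domain $U$ is the set of points at which all elements of $\mathcal{O}(Y')$ have nonnegative valuation. Then $\cW(U)\simeq\cW(Y'_0)$.
\end{lemma}

\begin{proof}
The base change alters neither $X(\KK)$ nor the domains $U_t$. By Theorem \ref{thm:main} over $C'$, we may therefore compute $\cW(U)$ using a finite set $F$ of generators of $\mathcal{O}(Y')$. Take $R$ large, and in particular larger than all critical values of $\sum|f|^2$ on $Y'_0$. The Stein domains $\{\sum|f|^2\leq R\}$ then form a smooth family across the central fibre.
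\end{proof}

For a closed cell $\sigma$ of a polyhedral complex $\Sigma$, let $\sigma^\circ$ be its relative interior, and let $\Star(\sigma)=\bigcup_{\sigma'\supset\sigma}(\sigma')^\circ$. This is an open subset of $|\Sigma|$.

\begin{lemma}\label{lem:cells}
Let $\Sigma$ be a finite rational polyhedral complex in $\R^n$. Let $\tau$ be a map from a subset of $X(\KK)$ to $|\Sigma|$, such that $U_Q=\tau^{-1}(Q)$ is a Weierstrass domain for every rational polytope $Q$. Assume that
\begin{equation}\label{eq:star}
\cK_{U_Q}=\cK_{U_w}\quad\text{whenever }Q\subset\Star(\sigma)\text{ and }w\in Q\cap\sigma^\circ\text{ is rational.}
\end{equation}
Then $\cW_\sigma=\cW(U_w)$ depends only on $\sigma$, there are localizations $\cW_\sigma\to\cW_{\sigma'}$ for $\sigma\subset\sigma'$, and
\[
\cW(U_{Q_0})\simeq\holim_{\sigma\in\Sigma}\cW_\sigma
\]
for every rational box $Q_0$ whose interior meets all the cells.
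\end{lemma}

\begin{proof}
For rational $w\in\sigma^\circ$ and $w'\in(\sigma')^\circ$ with $\sigma\subset\sigma'$, apply \eqref{eq:star} to the segment $[w,w']$. This gives $\cK_{U_w}\subset\cK_{U_{w'}}$, and proves the first two assertions.

Cover $|\Sigma|\cap Q_0$ by the closed simplices $Q_1,\dots,Q_k$ of its barycentric subdivision, and apply Theorem \ref{thm:main}. The terms with $Q_J=\emptyset$ are zero and form an upward closed set, so they may be omitted. What remains is a limit over the nerve $\mathcal{N}$ of the cover.

For $J\in\mathcal{N}$, the set $Q_J$ is a simplex of the barycentric subdivision. Hence there is a unique cell $\sigma(J)$ whose relative interior meets $Q_J$ and whose star contains $Q_J$. By \eqref{eq:star}, the diagram on $\mathcal{N}$ is pulled back along the order preserving map $J\mapsto\sigma(J)$. For each cell $\sigma$,
\[
\{J\mid\sigma(J)\subset\sigma\}=\{J\mid Q_J\cap\sigma\neq\emptyset\}.
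\]
This is the nerve of a finite cover of the nonempty polytope $\sigma\cap Q_0$ by polytopes, so it is contractible. By the cofinality theorem for homotopy limits, the limits over $\mathcal{N}$ and over $\Sigma$ agree.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trop}.}\label{ss:trop}
We apply Lemma \ref{lem:cells} with $\tau=\val$. A rational polytope $Q$ is cut out by inequalities $c+\langle a,\cdot\rangle\geq0$ with $(a,c)\in\Z^{n+1}$, and we include among them one with $a$ equal to each signed basis vector. The corresponding monomials $t^cz^a$ form a generating set $F_Q$ with $U(F_Q)=U_Q$. For a large box, $\cW(U_{Q_0})=\cW(X)$.

If $\ini_wX$ is smooth, then after extracting a root of $t$, the closure of $t^{-w}X$ in $C'\times(\C^*)^n$ is smooth over $C'$. Lemma \ref{lem:smooth} gives $\cW(U_w)\simeq\cW(\ini_wX)$. It remains to verify \eqref{eq:star}.

\step{The general case.}
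Choose a model whose list contains the sets $\{z_i\}$ and $\{z_i^{-1}\}$. The coordinates given by the latter define a proper linear map $\tau:\Gamma\to\R^n$ with image $\Trop(X)$. They also give
\[
\Log_t:=\tau\circ\Lambda_t=-\hbar(\log|z_1|,\dots,\log|z_n|).
\]
Up to an error $O(\hbar)$, the function $\hbar\phi_{F_Q}$ is the maximum of $0$ and the functions $-c-\langle a,\Log_t\rangle$. Since both signs of each $\log|z_i|$ occur among the $\ell_a$, Lemma \ref{lem:convex}(iii) applies. It gives $\cK_{U_Q}=\cK_{\tau^{-1}(Q)}$.

Call $\Sigma$ \textbf{sufficiently fine} if every $\tau(\overline{\Gamma}_I)$ is a union of closed cells of $\Sigma$. For $Q$ and $w$ as in \eqref{eq:star}, such a union meets $Q$ if and only if it contains $\sigma$, and hence if and only if it contains $w$. Thus $\tau^{-1}(Q)$ and $\tau^{-1}(w)$ meet the same closed cells of $\Gamma$. Now \eqref{eq:star} follows from Lemma \ref{lem:convex}(ii).

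\step{The sch\"on case.}
Suppose that the closed cones over the cells of $\Sigma$, together with their faces, form a fan in $\R^n\times\R_{\geq0}$. Let $\mathbb{P}_\Sigma$ be the associated toric variety over the $t$-line, pulled back to $C$, and let $\overline{X}$ be the closure of $X$ in it. The hypothesis in the last sentence of the theorem means that $\overline{X}$ is proper over $C$ and that the multiplication map $(\C^*)^n\times\overline{X}\to\mathbb{P}_\Sigma$ is smooth and surjective \cite{Tevelev,HK}. The subvarieties
\[
X^y=\{z\in(\C^*)^n\mid zy\in\overline{X}\},\qquad y\in\mathbb{P}_\Sigma,
\]
then form a smooth family, which includes all the initial degenerations.

Suppose that $t_k\to0$, that $x_k\in X_{t_k}$, and that $\Log_{t_k}(x_k)\to w'\in(\sigma')^\circ$. After passing to a subsequence, $x_k$ converges to a point $y\in\overline{X}$ in the orbit of some cell $\sigma''$. Monomials which are regular at $y$ stay bounded along the sequence, so $w'\in\sigma''$ and hence $\sigma'\subset\sigma''$. The variety $X^y$ is invariant under the stabilizer of $y$, whose Lie algebra contains all directions parallel to $\sigma''$. By smoothness, the tangent spaces at $1$ of $X^{x_k}=x_k^{-1}X_{t_k}$ converge to that of $X^y$. Therefore
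\begin{equation}\label{eq:tangent}
\text{every vector parallel to $\sigma'$ is a limit of vectors $d\log|z|(v_k)$ with $v_k\in T_{x_k}X_{t_k}$.}
\end{equation}

Let $Q$ and $w$ be as in \eqref{eq:star}. Choose a smooth function $f$ on $\R^n$, with positive definite Hessian and negative on $Q$, such that $Q'=\{f\leq0\}$ is a small compact neighbourhood of $Q$. In particular, we arrange that $Q'\cap\Trop(X)\subset\Star(\sigma)$. For a small $s_0>0$, consider
\[
V^s_t=\{x\in X_t\mid f(w+s^{-1}(\Log_tx-w))\leq0\},\qquad s\in[s_0,1].
\]
Let $w'\in\Trop(X)$ lie on the boundary of $w+s(Q'-w)\subset Q'$. The cell whose relative interior contains $w'$ also contains $w$, so $w'-w$ is parallel to that cell. Since $f(w)<0$, convexity shows that $f(w+s^{-1}(\,\cdot-w))$ has positive derivative at $w'$ in the direction $w'-w$. By \eqref{eq:tangent} and compactness, $0$ is a regular value of all the functions defining $V^s_t$, for all small $t$.

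Lemma \ref{lem:runge} gives $\cK(V^1)=\cK(V^{s_0})$. When $Q'$ and $s_0$ are small enough, \eqref{eq:squeeze} identifies these subcategories with $\cK_{U_Q}$ and $\cK_{U_w}$. This proves \eqref{eq:star} and completes the proof.\qed

\begin{remark}\label{rem:bounded}
If no cell contains a line, then the bounded faces of each cell form a contractible complex. By cofinality, the unbounded cells may then be omitted from the limit.
\end{remark}

\subsection{Proof of Theorem \ref{thm:snc}.}\label{ss:snc}
Let $F$ generate $\mathcal{O}(Y)$, and let $e_i$ be the canonical section of $\mathcal{O}(E_i)$. For $x\in U=U(F)$, put $\tau(x)=(\val e_i(x))_i\in\R^n$. This point lies in the simplicial complex $\Sigma$ with cells
\[
\sigma_I=\{w\in\R^I_{\geq0}\mid\langle m,w\rangle=1\},\qquad E_I\neq\emptyset.
\]

Since $Y$ is affine, there are finite sets $G_i^\pm\subset\mathcal{O}(X)$ which generate $\mathcal{O}_Y(\mp E_i)$. On $U$, the smallest valuation of an element of $G_i^\pm$ is $\pm\tau_i$. Within the hyperplane $\langle m,\cdot\rangle=1$, a rational polytope $Q$ is cut out by inequalities $\langle a,\cdot\rangle\geq0$ with $a\in\Z^n$. For each such $a$, adjoin to $F$ all products which have, for every $i$, exactly $|a_i|$ factors from $G_i^{\operatorname{sign}(a_i)}$. The resulting generating set $F_Q$ defines $U_Q$.

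Choose a model whose list contains $\{1\}\cup F$ and the $G_i^\pm$. The associated maps are regular on $Y$, and $(Y,Y_0)$ has simple normal crossings. We may therefore choose the resolution to be an isomorphism over $Y$ \cite[Section 10.4]{Kollar}. The polar divisor of $F$ has support exactly $\cX\setminus Y$. Thus $P_F$ is the part of $\Gamma$ spanned by the closures of the $E_i$. By transversality, every nonempty intersection of these closures meets $Y$. So $P_F$ is a copy of $\Sigma$, and each closed cell of $\Gamma$ meets it in a closed simplex or not at all.

By Lemma \ref{lem:convex}(iii), the domain $U_Q$ corresponds to the convex set $Q\cap|\Sigma|\subset P_F$. As in the previous subsection, \eqref{eq:star} follows from Lemma \ref{lem:convex}(ii). Lemma \ref{lem:cells} gives $\cW(U)\simeq\holim_I\cW_{\sigma_I}$.

To identify the terms, let $w\in\sigma_I^\circ$ be rational, and extract a root of $t$ so that all the $t^{w_i}$ are regular on $C'$. In the bundle of tuples of nonzero vectors $\zeta_i\in\mathcal{O}(E_i)$ over $Y\times_CC'$, consider the affine variety
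\[
Y'=\Big\{e_i=t^{w_i}\zeta_i\text{ for all }i,\quad\prod_i\zeta_i^{m_i}=1\Big\}.
\]
Away from $0$ it is the pullback of $X$. Its points over the valuation ring of $\KK$ form $U_w$, and its central fibre is $\widetilde{E}_I$. In local coordinates with $t=\prod_{i\in I}z_i^{m_i}$, it is the product of $\{\prod_{i\in I}\zeta_i^{m_i}=1\}$, a polydisc and a disc in $C'$. Hence it is smooth over $C'$, and Lemma \ref{lem:smooth} gives $\cW_{\sigma_I}\simeq\cW(\widetilde{E}_I)$.\qed

\section{Hyperplane Arrangements}\label{sec:arr}

We use the following consequence of \cite[Theorems 1.1 and 1.2]{LLLM}. If $\mathbb{V}$ is a simple real arrangement with a generic polarization $\xi$ and complexified complement $M(\mathbb{V})$, then
\[
\cW(M(\mathbb{V}),\xi)\simeq\Perf\widetilde{B}(\mathbb{V}).
\]
By stop removal \cite{GPS2}, $\cW(M(\mathbb{V}))$ is a localization of this category.

\begin{proof}[Proof of Corollary \ref{cor:arr}]
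The first assertion is contained in Theorem \ref{thm:trop}. For the second, let $M$ be one of the initial degenerations, written as the complement of hyperplanes $\{l_i=0\}$ in $\C^d$. Let $\mathbb{V}$ be a real polarized arrangement with the same number of hyperplanes $\{l_i'=0\}$, in general position together with the hyperplane at infinity. The affine variety
\[
Y'=\Big\{(t,z)\in\C\times\C^d\ \Big|\ \prod_i\big((1-t)l_i(z)+t\,l_i'(z)\big)\neq0\Big\}
\]
is smooth over $\C$, with central fibre $M$. By Theorem \ref{thm:main} and Lemma \ref{lem:smooth}, $\cW(M)$ is a localization of $\cW(Y'_t)$ for small $t>0$.

For all but finitely many $t\in\C$, the fibre $Y'_t$ is the complement of a simple normal crossing divisor in $\mathbb{P}^d$. The Liouville deformation type is constant in such a family \cite[Section 4]{SeidelBiased}. Hence $\cW(Y'_t)\simeq\cW(Y'_1)=\cW(M(\mathbb{V}))$.
\end{proof}

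\begin{example}
The six lines through pairs of four general points in $\mathbb{P}^2$ have four triple points, and their complement is $M_{0,5}$. Let $X_t\subset(\C^*)^5$ be the complement of a generic perturbation of these lines. The bounded cells of its tropicalization form a star with four edges. The initial degeneration is $M_{0,5}$ at the centre. At each outer vertex it is the complement $\Pi_2$ of three general lines in $\C^2$. Along each edge it is the complement $\C^*\times\Pi_1$ of three concurrent lines, where $\Pi_1$ is the pair of pants. Theorem \ref{thm:trop} and Remark \ref{rem:bounded} give
\[
\cW(X_t)\simeq\cW(M_{0,5})\times_{\cW(\C^*\times\Pi_1)^4}\cW(\Pi_2)^4.
\]
The central piece is not a finite cover of a product of pairs of pants, so this decomposition already lies outside the setting of \cite{MSZ}.
\end{example}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid. Homogeneous coordinate rings and mirror symmetry for toric varieties. \textit{Geom. Topol.} 10, 2006.

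\bibitem{AAEKO} M.~Abouzaid, D.~Auroux, A.~Efimov, L.~Katzarkov and D.~Orlov. Homological mirror symmetry for punctured spheres. \textit{J. Amer. Math. Soc.} 26, 2013.

\bibitem{AGV} M.~Abouzaid, Y.~Groman and U.~Varolgunes. Fukaya category with supports. arXiv:2609.35565.

\bibitem{AS} M.~Abouzaid and P.~Seidel. An open string analogue of Viterbo functoriality. \textit{Geom. Topol.} 14, 2010.

\bibitem{BPS} P.~Biran, L.~Polterovich and D.~Salamon. Propagation in Hamiltonian dynamics and relative symplectic homology. \textit{Duke Math. J.} 119, 2003.

\bibitem{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko. Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg. \textit{From Stein to Weinstein and Back}. American Mathematical Society, 2012.

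\bibitem{Demailly} J.-P.~Demailly. \textit{Complex Analytic and Differential Geometry}. Online book, 2012.

\bibitem{FP} J.~Fern\'andez de Bobadilla and T.~Pe\l ka. Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families. \textit{Ann. of Math.} 200, 2024.

\bibitem{GS1} B.~Gammage and V.~Shende. Mirror symmetry for very affine hypersurfaces. \textit{Acta Math.} 229, 2022.

\bibitem{GS2} B.~Gammage and V.~Shende. Homological mirror symmetry at large volume. \textit{Tunis. J. Math.} 5, 2023.

\bibitem{GPS1} S.~Ganatra, J.~Pardon and V.~Shende. Covariantly functorial wrapped Floer theory on Liouville sectors. \textit{Publ. Math. IH\'ES} 131, 2020.

\bibitem{GPS2} S.~Ganatra, J.~Pardon and V.~Shende. Sectorial descent for wrapped Fukaya categories. \textit{J. Amer. Math. Soc.} 37, 2024.

\bibitem{Grauert} H.~Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \textit{Ann. of Math.} 68, 1958.

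\bibitem{HK} D.~Helm and E.~Katz. Monodromy filtrations and the topology of tropical varieties. \textit{Canad. J. Math.} 64, 2012.

\bibitem{HS1} M.~Hu and V.~Shende. Sinks and mirrors. arXiv:2611.11660.

\bibitem{HS2} M.~Hu and V.~Shende. Ice and mirrors. arXiv:2611.21484.

\bibitem{KP} E.~Katz and S.~Payne. Realization spaces for tropical fans. In \textit{Combinatorial Aspects of Commutative Algebra and Algebraic Geometry}, Abel Symp. 6, Springer, 2011.

\bibitem{Kollar} J.~Koll\'ar. \textit{Singularities of the Minimal Model Program}. Cambridge University Press, 2013.

\bibitem{Lee} H.~Lee. Homological mirror symmetry for open Riemann surfaces from pair-of-pants decompositions. arXiv:1608.04473.

\bibitem{LLLM} S.~Lee, Y.~Li, S.-Y.~Liu and C.~Y.~Mak. Fukaya categories of hyperplane arrangements. arXiv:2405.05856.

\bibitem{LP} Y.~Lekili and A.~Polishchuk. Homological mirror symmetry for higher-dimensional pairs of pants. \textit{Compos. Math.} 156, 2020.

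\bibitem{McLean} M.~McLean. The growth rate of symplectic homology and affine varieties. \textit{Geom. Funct. Anal.} 22, 2012.

\bibitem{Mikhalkin} G.~Mikhalkin. Decomposition into pairs-of-pants for complex algebraic hypersurfaces. \textit{Topology} 43, 2004.

\bibitem{MSZ} H.~Morimura, N.~Sibilla and P.~Zhou. Homological mirror symmetry for complete intersections in algebraic tori. arXiv:2303.06955.

\bibitem{Nadler} D.~Nadler. Wrapped microlocal sheaves on pairs of pants. arXiv:1604.00114.

\bibitem{Pascaleff} J.~Pascaleff. Examples of homological mirror symmetry via Zariski descent. arXiv:2611.14310.

\bibitem{PS} J.~Pascaleff and N.~Sibilla. Topological Fukaya category and mirror symmetry for punctured surfaces. \textit{Compos. Math.} 155, 2019.

\bibitem{SeidelBiased} P.~Seidel. A biased view of symplectic cohomology. In \textit{Current Developments in Mathematics 2006}, International Press, 2008.

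\bibitem{Seidel} P.~Seidel. Some speculations on pairs-of-pants decompositions and Fukaya categories. arXiv:1004.0906.

\bibitem{Tate} J.~Tate. Rigid analytic spaces. \textit{Invent. Math.} 12, 1971.

\bibitem{Tevelev} J.~Tevelev. Compactifications of subvarieties of tori. \textit{Amer. J. Math.} 129, 2007.

\bibitem{TT} R.~W.~Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \textit{The Grothendieck Festschrift III}, Birkh\"auser, 1990.

\bibitem{Varolgunes} U.~Varolgunes. Mayer--Vietoris property for relative symplectic cohomology. \textit{Geom. Topol.} 25, 2021.

\bibitem{Viterbo} C.~Viterbo. Functors and computations in Floer homology with applications, I. \textit{Geom. Funct. Anal.} 9, 1999.

\end{thebibliography}

\end{document}
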